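\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}

\newcommand{\dimo}[1]{\medskip\noindent\textit{Proof of #1}.\ }
\newcommand{\finedimo}{\hfill$\square$\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\so}[1]{\underline{#1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Surface branched covers\\ of genus at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A branched cover of the sphere of degree $d$ gives a partition of
$d$ at each branching point, and the Riemann-Hurwitz formula recovers from
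these partitions the genus $g$ of the covering surface. The Hurwitz problem
is to decide which collections of partitions compatible with the formula
(\emph{candidate covers}) actually occur. Song, Wen and Zhang recently showed
that all of them do if $d$ is prime. We consider arbitrary degree and prove that:
\begin{itemize}
\item Every candidate with $g\ge3$ and $d\ne4$ is realizable, and neither
hypothesis can be weakened;
\item For $g=2$ and large $d$ there is one exception in each even degree and
none in odd degree;
\item For $d\ge10^{10}$, all candidates with $g\ge1$ are realizable if and only
if $d$ is coprime to $6$.
\end{itemize}
The proofs rest on a $p$-adic surgery, for a prime $p$ smaller than $d$.
\end{abstract}

\section*{Introduction}
We study the Hurwitz existence problem~\cite{Hurwitz} for branched covers of
the sphere. Outside degree $4$, we show that the Riemann-Hurwitz formula is
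the only obstruction once the covering surface has genus three or more.
The spherical and Euclidean orbifold covers analyzed by Pascali and
Petronio~\cite{PP} enter the proof as building blocks for covers of
hyperbolic type.

\paragraph{Candidate branched covers and the realizability problem}
If $\Pi$ is a partition of $d$, let $\ell(\Pi)$ be its length and set
$\nu(\Pi)=d-\ell(\Pi)$. Inside a partition, $k^j$ stands for $j$ entries equal
to $k$. A \emph{candidate cover} of degree $d$ and genus $g\ge0$ is a collection
$\cC=(\Pi_1,\ldots,\Pi_n)$ of partitions of $d$, different from $(1^d)$, such that
$$\nu(\Pi_1)+\ldots+\nu(\Pi_n)=2d-2+2g.$$
For $n=3$ this reads $\ell(\Pi_1)+\ell(\Pi_2)+\ell(\Pi_3)=d+2-2g$.
We call $\cC$ \emph{realizable} if some closed connected orientable surface,
necessarily of genus $g$, covers the sphere $S$ with $n$ branching points and
with local degrees $\Pi_i$ over the $i$-th one. Equivalently, there are
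permutations of types $\Pi_1,\ldots,\Pi_n$ that have trivial product and
generate a transitive group. Otherwise $\cC$ is \emph{exceptional}. Over a base
of positive genus the analogous problem has no exceptions~\cite{EKS}.

\paragraph{Known results}
We refer to~\cite{survey} for a survey. Edmonds, Kulkarni and Stong~\cite{EKS}
proved that a candidate is realizable if $d\ne4$ and $g\ge(d-1)/2$, and that
the exceptions in degree $4$ are the candidates $((2,2),\ldots,(2,2),(3,1))$,
which exist in every genus. They also showed:

\begin{thm}[{\cite[Proposition 5.2]{EKS}}]\label{cycle:thm}
A candidate containing the partition $(d)$ is realizable.
\end{thm}

Candidates containing a partition of length $2$ were settled by
Pakovich~\cite{Pako} and by Baroni and Petronio~\cite{BP}. Those inducing a
cover between 2-orbifolds of non-negative Euler characteristic were settled
in~\cite{PP}; they all have $g\le1$. They gave evidence for the prime-degree
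conjecture of~\cite{EKS}, which was proved in a preprint of September 2026:

\begin{thm}[Song, Wen and Zhang~\cite{SWZ}]\label{prime:thm}
A candidate of prime degree is realizable.
\end{thm}

A stronger conjecture of Zieve (see~\cite{LSXYZ}) predicts realizability
whenever $\gcd(\Pi_i)=1$ for all $i$ and $\sum_i(1-1/{\rm lcm}(\Pi_i))\ne2$.
Liu, Sun, Xu, Ye and Zhou~\cite{LSXYZ} have reduced it to the case $n=3$.

\paragraph{Main new results}
Our first theorem replaces the bound $(d-1)/2$ of~\cite{EKS} by the best
possible constant.

\begin{thm}\label{three:thm}
Every candidate cover of genus $g\ge3$ and degree $d\ne4$ is realizable.
\end{thm}

Genus $2$ cannot be included, because for $k\ge4$ the candidate
$$\cQ_k=\big((2^k),(2^k),(2^k),(2^{k-4},3,5)\big)$$
has genus $2$ and is exceptional, as follows from~\cite{MS}. Up to finitely
many cases there is no other exception in this genus:

\begin{thm}\label{two:thm}
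There exists $d_0$ such that a candidate cover of genus $2$ and degree
$d\ge d_0$ is exceptional if and only if $d=2k$ and the candidate is $\cQ_k$.
\end{thm}

For positive genus and large degree, primality in Theorem~\ref{prime:thm} can be
replaced by a congruence:

\begin{thm}\label{one:thm}
Let $d\ge10^{10}$. All the candidate covers of degree $d$ and genus $g\ge1$ are
realizable if and only if $d$ is coprime to $6$.
\end{thm}

In particular Zieve's conjecture holds for $g\ge3$, and for $g=2$ with at most
finitely many exceptions. We do not prove it for $g\le1$ beyond
Theorem~\ref{one:thm}, and our $d_0$ is not effective.

\paragraph{The method}
We write $d=p+b$ with $p$ prime and $b<p$. We then show
(Theorem~\ref{patch:thm}) that it is enough to construct $b$ sheets of the cover,
and that these may have wrong local degrees at a few points, the number allowed
depending on $g$. The other $p$ sheets come from deforming the Frobenius map.

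Constructing three-point covers from their inseparable reduction is an idea of
Wewers~\cite{Wewers}, and it was applied to the Hurwitz problem in degree $p$
in~\cite{SWZ}. Lemma~\ref{moment:lem} is a form of a criterion of
Henrio~\cite{Henrio}, also used in~\cite{SWZ}. Gluing covers along $p$-adic
annuli is the patching method of Harbater~\cite{Harbater}, and the rational
function used in Lemma~\ref{normal:lem} is a special case of those
of Zannier~\cite{Zannier}. The new ingredient is the attachment of $b$
arbitrary further sheets. We prove the required lifting statement directly, and
we use Theorem~\ref{prime:thm} only for degrees below $10^{10}$.

\section{A $p$-adic approach to the problem}\label{padic:sec}
Here and in the next two sections $\cC=(\Pi_1,\Pi_2,\Pi_3)$ is a candidate of
degree $d$ and genus $g$. We identify $S$ with $\PP^1$ and place the branching
points at $v_1=0$, $v_2=1$, $v_3=\infty$.

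\paragraph{Patches}
A \emph{patch} for $\cC$ is a branched cover $h:Y\to S$, with $Y$ closed,
oriented and possibly disconnected, together with a finite set $M\subset Y$ of
\emph{sockets}, such that:
\begin{itemize}
\item Every component of $Y$ contains a socket;
\item The local degrees at the points of $h^{-1}(v_i)\setminus M$ form a
subcollection of $\Pi_i$, counted with multiplicity. We call these entries of
$\Pi_i$ \emph{used};
\item Outside $h^{-1}(\{v_1,v_2,v_3\})$, every critical point is a socket, and
distinct sockets have distinct images.
\end{itemize}
A socket is \emph{main} if it lies over some $v_i$, and \emph{extra} otherwise.
Its \emph{size} is its local degree, which may be $1$. The \emph{cost} of the
patch is $|M|-\chi(Y)/2$. Cost is additive over components, and a connected
patch of genus $\gamma$ costs $\gamma+|M|-1$. We describe a patch without extra
sockets by its three partitions, with the sockets underlined.

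\begin{thm}\label{patch:thm}
Let $d=p+b$, where $p$ is an odd prime and $1\le b<p$. If $\cC$ has a patch of
degree $b$ and cost at most $g$, then $\cC$ is realizable.
\end{thm}

The proof takes the following steps:
\begin{itemize}
\item We normalize the patch;
\item We solve an equation in characteristic $p$ and lift the solution;
\item We obtain a rational function $F$ that has the unused entries of $\cC$ as
local degrees, and one superfluous disc for each socket;
\item We replace these discs by the patch.
\end{itemize}

\paragraph{Normalization of the patch}
Let $\cW_i$ be the list of \emph{weights} consisting of the unused entries of
$\Pi_i$ and of $-m$ for each socket of size $m$ over $v_i$. Its sum is $p$.
Let $n_i$ be its length, and let $e_1,\ldots,e_r$ be the sizes of the extra sockets.

\begin{lem}\label{normal:lem}
We can assume that no non-empty proper sublist of any $\cW_i$ has sum divisible
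by $p$, and that
\begin{equation}\label{count:eq}
n_1+n_2+n_3+\sum_{j=1}^r(e_j+1)=p+2.
\end{equation}
\end{lem}

\begin{proof}
The sum of a sublist lies between $-b$ and $p+b$. So if the first condition
fails, then, passing to the complement if necessary, some non-empty sublist has
sum $0$. Take a minimal one. It consists of sockets of sizes $m_1,\ldots,m_a$
and unused entries $k_1,\ldots,k_{a'}$, having the same sum $m$.

Cut $\{1,\ldots,m\}$ into consecutive intervals of lengths $m_1,\ldots,m_a$, and
let $\pi$ shift each interval cyclically by one. Define $\pi'$ in the same way
from $k_1,\ldots,k_{a'}$. By minimality, $m$ is the only common right end of two
intervals. Hence $\langle\pi,\pi'\rangle$ is transitive, and $\pi^{-1}\pi'$ moves
at most the $a+a'-1$ right ends. The Riemann-Hurwitz formula then forces
$\pi^{-1}\pi'$ to be one cycle on these ends, and the associated cover to have
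genus $0$. We get a rational function with poles of orders $m_1,\ldots,m_a$,
zeros of orders $k_1,\ldots,k_{a'}$, and at most one other critical point.

Delete from this cover the preimage of a small disc about $\infty$. What remains
is a sphere with $a$ holes covering a disc. Substitute it in $Y$ for small discs
about the $a$ sockets, so that the zeros lie over $v_i$. Declare the other
critical point (or a generic point, if there is none) an extra socket. The result
is a patch. Since $|M|$ has changed by $1-a$ and $\chi(Y)$ by $2-2a$, it has the
same cost. It has fewer main sockets, so the process ends.

Now add extra sockets of size $1$ until the cost is exactly $g$. If there are
$t$ used entries and $t'$ main sockets, then
$$\chi(Y)=t+t'-b-\sum_j(e_j-1),\qquad n_1+n_2+n_3=d+2-2g-t+t'.$$
So the left side of~(\ref{count:eq}) equals $p+2-2g+2|M|-\chi(Y)=p+2$.
\end{proof}

Note that $1\le n_i\le p$ by~(\ref{count:eq}), and that all sockets have size
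less than $p$.

\paragraph{An equation in characteristic $p$}
Let $\F$ be an algebraic closure of $\F_p$, and set
$$G=\frac{x^p+(1-x)^p-1}p\in\Z[x],\qquad E=\prod_{j=1}^r(x-s_j)^{e_j}.$$
We consider tuples $(s_1,\ldots,s_r;\psi_1,\psi_2,\psi_3)$ in which:
\begin{itemize}
\item The $s_j$ are distinct elements of $\F\setminus\{0,1\}$;
\item $\psi_1,\psi_2\in\F(x)$ are regular at $\infty$, and both
$x^{n_1-1}E\psi_1$ and $(1-x)^{n_2-1}E\psi_2$ are polynomials;
\item $\psi_3\in\F[x]$ has degree at most $n_3-1$, and $\psi_3(0)=0$.
\end{itemize}

\begin{lem}\label{modp:lem}
The set of such tuples satisfying
\begin{equation}\label{modp:eq}
G+x^p\psi_1+(1-x)^p\psi_2=\psi_3
\end{equation}
is finite and non-empty. For each of them, $\psi_1$ has a pole of order exactly
$e_j$ at $s_j$, and $\psi_i$ has a pole of order exactly $n_i-1$ at $v_i$
whenever $n_i\ge2$.
\end{lem}

\begin{proof}
All the $O$-symbols refer to expansions at $\infty$. Put $G_0=x^{-p}G$ and
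$Q=x^{n_1-1}(1-x)^{n_2-1}E$. By~(\ref{count:eq}), $\deg Q=p-n_3-r$. With
$\psi=\psi_1-\psi_2$, equation~(\ref{modp:eq}) reads
$x^p(\psi+G_0)=\psi_3-\psi_2$. It therefore implies
\begin{equation}\label{pade:eq}
Q\psi\in\F[x],\qquad Q\cdot(\psi+G_0)=O(x^{-r-1}).
\end{equation}
Conversely, each $\psi$ satisfying~(\ref{pade:eq}) comes from exactly one
solution. Namely, $\psi_3$ is the polynomial part of $x^p(\psi+G_0)$ without its
constant term, and
$$\psi_2=\psi_3-G-x^p\psi,\qquad \psi_1=\psi_3-G+(1-x)^p\psi.$$

A function $\psi$ satisfying~(\ref{pade:eq}) exists if and only if the
coefficients of $x^{-1},\ldots,x^{-r}$ in $QG_0$ vanish, and it is then unique.
Replace each factor $x-s_j$ of $Q$ by $a_jx-b_j$. These $r$ coefficients become
forms of multidegree $(e_1,\ldots,e_r)$ on $(\PP^1)^r$. This multidegree is
ample, so their common zero set $\mathcal Z$ is non-empty.

Take a point of $\mathcal Z$. The corresponding $Q$ has some degree
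$\kappa\le p-1-r$, and there is $\psi$ satisfying~(\ref{pade:eq}), so that
$\psi+G_0=O(x^{-\kappa-r-1})$. From $G'=x^{p-1}-(1-x)^{p-1}$ we get
$G_0'=-\frac1{x(x-1)}+\frac{x^{-p}}{x-1}$. Therefore
$$\eta:=\psi'-\frac1{x(x-1)}=(\psi+G_0)'-\frac{x^{-p}}{x-1}=O(x^{-\kappa-r-2}).$$
Moreover $\eta\ne0$, because its residue at $0$ is $1$. Let $r'\le r$ be the
number of distinct values $s\ne0,1,\infty$ among the $s_j=b_j/a_j$. The product
of $\eta$ with $x(x-1)Q\prod_s(x-s)$ is a non-zero polynomial, and it is
$O(x^{r'-r})$. Hence $r'=r$ and this polynomial is constant.

So at each point of $\mathcal Z$ the $s_j$ are finite, distinct and different
from $0$ and $1$. Thus $\mathcal Z$ is both projective and affine, hence finite.
Also, $\eta$ has poles of orders exactly $n_1$, $n_2$, $e_j+1$ at $0$, $1$, $s_j$,
and a zero of order exactly $p+2-n_3$ at $\infty$. The poles of $\psi$ are
therefore as large as~(\ref{pade:eq}) allows, and for $n_3\ge2$ the function
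$x^p(\psi+G_0)$ has a pole of order exactly $n_3-1$ at $\infty$. The last
assertion follows from the formulae for the $\psi_i$.
\end{proof}

\paragraph{Lifting to characteristic zero}
Attach an unknown $\alpha_w$ to each weight $w$ in $\cW_i$, except that for one
positive weight in each list we fix $\alpha_w=0$. Define integral forms $H_{ik}$
of degree $k$ by
$$\prod_{w\in\cW_i,\ w>0}(1-\alpha_wt)^w-\prod_{w\in\cW_i,\ w<0}(1-\alpha_wt)^{-w}
=\sum_{k\ge1}H_{ik}(\alpha)\,t^k.$$

\begin{lem}\label{moment:lem}
Let $n_i\ge2$. Over $\F$, the map $(H_{i1},\ldots,H_{i,n_i-1})$ from $\F^{n_i-1}$
to itself is finite and surjective. If it takes the value $(0,\ldots,0,u)$ with
$u\ne0$, then the $\alpha_w$ for $w\in\cW_i$ are pairwise distinct.
\end{lem}

\begin{proof}
Suppose $\alpha\ne0$ and $H_{i1}=\ldots=H_{ik}=0$. Then
$\prod_w(1-\alpha_wt)^w\equiv1$ modulo $t^{k+1}$, and the logarithmic derivative
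gives $\sum_ww\alpha_w^l=0$ for $1\le l\le k$. The weights sharing one non-zero
value of $\alpha_w$ form a proper sublist, so their sum is non-zero in $\F$.
By Vandermonde, the $\alpha_w$ take more than $k$ distinct non-zero values.
For $k=n_i-1$ this is impossible. So the forms have no non-trivial common zero,
which gives the first assertion. The case $k=n_i-2$ gives the second.
\end{proof}

Let $\cO$ be the ring of integers of a finite extension of $\mathbb Q_p$
containing elements $\rho_i$ with $\rho_i^{n_i-1}=p$. (If $n_i=1$ take $\rho_i=p$;
it plays no role.) Set
$$(X_1,Z_1)=(x,1),\qquad (X_2,Z_2)=(1-x,1),\qquad (X_3,Z_3)=(1,x),$$
so that $\xi_i=X_i/Z_i$ is a coordinate vanishing at $v_i$. With $w$ ranging in
$\cW_i$, put
$$P_i=\prod_{w>0}(X_i-\rho_i\alpha_wZ_i)^w,\qquad
D_i=\prod_{w<0}(X_i-\rho_i\alpha_wZ_i)^{-w},\qquad R_i=P_i/D_i.$$
Let $\mu_i$ be the total size of the sockets over $v_i$, and let
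$\mu=\mu_1+\mu_2+\mu_3$ and $e=e_1+\ldots+e_r$. We introduce unknowns $u_{ik}$
and impose
\begin{equation}\label{H:eq}
H_{ik}(\alpha)=\rho_i^{\,n_i-1-k}u_{ik}\qquad(1\le k<n_i).
\end{equation}
These equations give $P_i=X_i^pD_i+pW_i$, where
$$W_i=\sum_{1\le k<n_i}u_{ik}X_i^{p+\mu_i-k}Z_i^k+
\sum_{k\ge n_i}\rho_i^{\,k-n_i+1}H_{ik}(\alpha)X_i^{p+\mu_i-k}Z_i^k.$$
The remaining unknowns are $s_1,\ldots,s_r$ and the coefficients of two
polynomials $V_1$ and $V_2$, of degrees at most $\mu_2+e$ and $\mu_1+\mu_3+e$.
We want to have
\begin{equation}\label{abc:eq}
R_1U_1+R_2U_2=R_3,\quad\hbox{where}\quad
U_1=1+\frac{pV_1}{D_2E},\quad U_2=1+\frac{pV_2}{D_1D_3E}.
\end{equation}
Given~(\ref{H:eq}), multiplication by $D_1D_2D_3E/p$ turns this into
\begin{equation}\label{poly:eq}
E\,(GD_1D_2D_3+W_1D_2D_3+W_2D_1D_3-W_3D_1D_2)+P_1D_3V_1+P_2V_2=0.
\end{equation}

\begin{lem}\label{lift:lem}
The system (\ref{H:eq}), (\ref{poly:eq}) has a solution in the integers of $\C_p$
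such that, modulo the maximal ideal, the points $0,1,s_1,\ldots,s_r$ are
distinct, the $\alpha_w$ in each list are distinct, and $V_1(s_j)\ne0$ for all $j$.
\end{lem}

\begin{proof}
There are as many equations~(\ref{H:eq}) as unknowns $\alpha_w$.
Identity~(\ref{poly:eq}) has degree at most $p+\mu+e$ in $x$, so it amounts to
$p+\mu+e+1$ equations over $\cO$. By~(\ref{count:eq}), this is also the number
$\sum(n_i-1)+r+\mu+2e+2$ of the other unknowns. So we have $N$ equations in $N$
unknowns, for some $N$.

Reduce modulo the maximal ideal, and restrict to the open set where
$0,1,s_1,\ldots,s_r$ are distinct. Then $P_i=X_i^{p+\mu_i}$ and
$D_i=X_i^{\mu_i}$, and~(\ref{poly:eq}) becomes~(\ref{modp:eq}) with
$$\psi_1=\sum_k\frac{u_{1k}}{x^k}+\frac{V_1}{(1-x)^{\mu_2}E},\quad
\psi_2=\sum_k\frac{u_{2k}}{(1-x)^k}+\frac{V_2}{x^{\mu_1}E},\quad
\psi_3=\sum_ku_{3k}x^k.$$
Equation~(\ref{modp:eq}) forces $\psi_1$ to be regular at $1$, and $\psi_2$ to be
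regular at $0$ and $\infty$. So the solutions $(s,u,V)$ correspond bijectively to
the tuples of Lemma~\ref{modp:lem}, and they satisfy $u_{i,n_i-1}\ne0$ (for
$n_i\ge2$) and $V_1(s_j)\ne0$. Equations~(\ref{H:eq}) reduce to $H_{ik}=0$ for
$k<n_i-1$ and $H_{i,n_i-1}=u_{i,n_i-1}$. By Lemma~\ref{moment:lem}, the reduced
system has an isolated solution with all the stated properties.

Enlarge $\cO$ so that this point is rational over the residue field. The complete
local ring $A$ of the system at this point is a quotient of
$\cO[[t_1,\ldots,t_N]]$ by $N$ elements, so $\dim A\ge1$. Since $A/pA$ is Artinian,
$A$ is finite over $\cO$ and $A[1/p]\ne0$. Hence $A$ maps to the integers of
$\C_p$, which gives the required solution.
\end{proof}

\paragraph{The auxiliary rational function}
Fix a solution as in Lemma~\ref{lift:lem}. From now on we work with Berkovich
analytic curves over $\C_p$. We call $0,1,\infty,s_1^p,\ldots,s_r^p$ the
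\emph{marked values}; they lie in distinct residue discs. To a marked value $v$
we associate the coordinate $\xi_v$, equal to $\xi_i$ for $v=v_i$ and to
$x-s_j^p$ for $v=s_j^p$. For a socket $\sigma$ of size $m_\sigma$, we let
$v(\sigma)$ be $v_i$ if $\sigma$ lies over $v_i$, and $s_j^p$ if $\sigma$ is the
$j$-th extra socket.

\begin{lem}\label{aux:lem}
The function $F=R_1U_1/R_3$ has degree $p+\sum_\sigma m_\sigma$, and there are
pairwise disjoint open discs $B_\sigma\subset\PP^1$ such that:
\begin{itemize}
\item $F$ maps $B_\sigma$ onto $\{|\xi_{v(\sigma)}|>\delta_\sigma\}$ for some
$\delta_\sigma<1$, and $\xi_{v(\sigma)}\circ F=y^{-m_\sigma}$ for a suitable
coordinate $y$ on $B_\sigma$;
\item Outside these discs, $F$ is ramified only over $v_1,v_2,v_3$, and its local
degrees over $v_i$ are the unused entries of $\Pi_i$.
\end{itemize}
\end{lem}

\begin{proof}
By~(\ref{abc:eq}) we have $1-F=R_2U_2/R_3$. So on the disc $|\xi_i|<1$
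$$\xi_i\circ F=\phi_i\cdot\prod_{w\in\cW_i}(\xi_i-\rho_i\alpha_w)^w,$$
where $\phi_1=U_1/R_3$, $\phi_2=U_2/R_3$ and $\phi_3=x^p/(R_1U_1)$ are analytic of
absolute value $1$ on the respective discs. Each positive weight $w$ thus gives a
point over $v_i$ of local degree $w$. If the weight $w=-m$ comes from a socket
$\sigma$, set $\zeta=\xi_i-\rho_i\alpha_w$ and $B_\sigma=\{|\zeta|<|\rho_i|\}$.
This disc contains no other point $\xi_i=\rho_i\alpha_{w'}$. On it,
$\xi_i\circ F=\zeta^{-m}\phi$ with $|\phi|=|\rho_i|^{p+m}$.

If $\sigma$ is the $j$-th extra socket, set $\zeta=x-s_j$ and $m=e_j$. On
$|\zeta|<1$, both $(R_1/R_3-x^p)/p$ and $(x^p-s_j^p-\zeta^p)/p$ are analytic and
bounded by $1$, and $|V_1|=1$. Hence $F-s_j^p=\zeta^p+p\,\zeta^{-m}\phi_0$ with
$\phi_0$ analytic and $|\phi_0|=1$. On $B_\sigma=\{|\zeta|<|p|^{1/(p+m)}\}$ we get
$F-s_j^p=\zeta^{-m}\phi$ with $|\phi|=|p|$.

In both cases $\phi$ has an analytic $m$-th root, because $p\nmid m$, and
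$y=\zeta\phi^{-1/m}$ is a coordinate on $B_\sigma$. This proves the first
property, with $\delta_\sigma=|\rho_i|^p$ or $\delta_\sigma=|p|^{p/(p+m)}$.

The formula for $F$ shows that $\deg F\le p+\mu+e$. Over $v_i$ we have found
points of total multiplicity $p+\mu_i$ from the positive weights, and $m_\sigma$
more in each $B_\sigma$ with $v(\sigma)\ne v_i$. These add up to $p+\mu+e$. So
this is the degree, and $v_i$ has no other preimages. Finally, the positive
weights and the centres of the discs have total ramification
$$\sum_{w>0}(w-1)+\sum_\sigma(m_\sigma-1)=3p+2\mu-\sum_in_i+e-r=2(p+\mu+e)-2,$$
by~(\ref{count:eq}). So $F$ has no other critical points.
\end{proof}

\paragraph{Surgery}
We can now attach the patch.

\dimo{Theorem~\ref{patch:thm}}
Fix a field isomorphism $\C\cong\C_p$. By Riemann's existence theorem we can view
$h:Y\to\PP^1$ as an algebraic cover over $\C_p$ with $h(\sigma)=v(\sigma)$ for all
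$\sigma$. For a marked value $v$, let $\Delta_v=\{|\xi_v|<1\}$. Over $\Delta_v$
the cover $h$ is branched at $v$ only, and its monodromy group has order prime to
$p$, since $b<p$. A connected \'etale Galois cover of an annulus of degree prime
to $p$ is a Kummer cover~\cite[Theorem 6.3.5]{Berk}. It follows that each socket
$\sigma$ is the centre of a component $C_\sigma$ of $h^{-1}(\Delta_{v(\sigma)})$,
which is a disc with a coordinate $t$ such that
$\xi_{v(\sigma)}\circ h=t^{m_\sigma}$.

Choose $\delta<1$ larger than all the $\delta_\sigma$, and let $\Omega$ be the
complement of the discs $\{|\xi_v|\le\delta\}$. Then $\Omega$ and the pairwise
disjoint $\Delta_v$ form an open cover of $\PP^1$. Over these sets we take,
respectively,
$$\Big(F^{-1}(\Omega)\setminus\bigcup_\sigma B_\sigma\Big)\sqcup h^{-1}(\Omega),$$
$$\Big(F^{-1}(\Delta_v)\setminus\bigcup_{v(\sigma)\ne v}B_\sigma\Big)\sqcup
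\Big(h^{-1}(\Delta_v)\setminus\bigcup_{v(\sigma)=v}C_\sigma\Big).$$
By Lemma~\ref{aux:lem} the sets removed are unions of connected components, so
these are finite covers of degree $p+b=d$. Over the annulus
$\Omega\cap\Delta_v$ they differ only as follows: for each $\sigma$ with
$v(\sigma)=v$, the first contains an annulus of $C_\sigma$ where the second
contains an annulus of $B_\sigma$. We identify these two annuli by $t=1/y$,
which is compatible with the projections.

The result is a finite cover $f:\widetilde\Sigma\to\PP^1$ by a smooth curve, and
it is algebraic by GAGA. The curve $\widetilde\Sigma$ is the union of $\PP^1$ and
$Y$, each with finitely many disjoint closed discs removed, glued along the
annuli. It is connected, because each component of $Y$ contains a socket. The
centres of the $B_\sigma$ and of the $C_\sigma$ have been discarded, so $f$ is
branched over $v_1,v_2,v_3$ only. Over $v_i$, the function $F$ contributes the
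unused entries of $\Pi_i$ and $h$ contributes the used ones. Viewed over $\C$,
the cover $f$ realizes $\cC$.
\finedimo

\paragraph{First applications}
The following patches require almost nothing of $\cC$.

\begin{lem}\label{easy:lem}
\textup{(a)} If $b\ge1$ and $2g\ge b+3$, then $\cC$ has a patch of degree $b$ and
cost at most $g$.

\textup{(b)} Let $d=q+1$ with $q$ an odd prime. Then $\cC$ is realizable if
$g\ge2$, and also if $g=1$ and some $\Pi_i$ contains an entry $1$.
\end{lem}

\begin{proof}
For (a) use $(\so b),(\so b),(\so b)$ if $b$ is odd, and
$(\so b),(\so b),(\so{b-1},\so1)$ if $b$ is even. These covers exist by
Theorem~\ref{cycle:thm} (trivially for $b\le2$), and their cost is
$\lceil(b+3)/2\rceil$. For (b) apply Theorem~\ref{patch:thm} to the patch
$(\so1),(\so1),(\so1)$ of cost $2$, or to $(1),(\so1),(\so1)$ of cost $1$.
\end{proof}

\section{Large degree}\label{large:sec}
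In this section we build patches from orbifold covers and prove:

\begin{prop}\label{large:prop}
A candidate $\cC=(\Pi_1,\Pi_2,\Pi_3)$ of degree $d\ge10^{10}$ is realizable in
each of the following cases:
\begin{itemize}
\item $g\ge3$;
\item $g\ge1$ and $d$ is coprime to $6$;
\item $g=2$ and $d$ is sufficiently large.
\end{itemize}
\end{prop}

\paragraph{Primes close to the degree}
Set $\beta=d/250$.

\begin{lem}\label{primes:lem}
\textup{(a)} Let $d\ge10^{10}$ and $L\in\{3,4,6,12,24,60\}$. Each invertible class
modulo $L$ contains a prime $p$ with $12<d-p\le\beta$.

\textup{(b)} For large $d$ and for each of the forms $x^2+y^2$ and $x^2+xy+y^2$,
there is a prime $p$ such that $1\le d-p\le\beta$ and $d-p$ is a value of the form.
\end{lem}

\begin{proof}
Let $\theta(x;L,a)$ be the sum of $\log p$ over the primes $p\le x$ congruent to
$a$ modulo $L$. By~\cite[Theorem 1.2]{BMOR}, if $3\le L\le10^4$, $\gcd(a,L)=1$ and
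$x\ge8\cdot10^9$, then $|\theta(x;L,a)-x/\varphi(L)|<x/(840\log x)$. Since
$\varphi(L)\le16$ and $\log(d-\beta)>23$, part (a) follows from
$$\theta(d-13;L,a)-\theta(d-\beta;L,a)\ge\frac{\beta-13}{16}-\frac{2d}{840\cdot23}>0.$$

For (b), let $\chi$ be the non-trivial character modulo $4$ or $3$, respectively.
Then $(1*\chi)(b)\ne0$ exactly when $b$ is a value of the form. With $\Lambda$ the
von Mangoldt function, \cite[Theorem 2.2]{ABL} gives
$$\sum_{d-\beta<m\le d-1}\Lambda(m)\,(1*\chi)(d-m)=C\beta+O\big(d/\log^2d\big),$$
where, with $l$ ranging over the primes,
$$C\ge\tfrac12L(1,\chi)\prod_{l\nmid d}\Big(1+\frac{\chi(l)}{l(l-1)}\Big)
\prod_{l\mid d}\Big(1-\frac{\chi(l)}l\Big)\gg\frac1{\log\log d}.$$
Proper prime powers contribute $O(d^{2/3})$, so some prime contributes.
\end{proof}

\paragraph{The type of a candidate}
Let $k_i$ be the least $k\le6$ such that the entries of $\Pi_i$ equal to $k$ have
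sum at least $\beta$, and let $k_i=7$ if there is no such $k$. We order the
partitions so that $k_1\le k_2\le k_3$. If $k_i\le6$, a patch of degree at most
$\beta$ can use the entry $k_i$ of $\Pi_i$ as often as needed. To prove
Proposition~\ref{large:prop} we go through the possible triples $(k_1,k_2,k_3)$.
In each case we find a prime $p$ with $1\le b=d-p\le\beta$ and a patch of degree
$b$ to which Theorem~\ref{patch:thm} applies.

\paragraph{The hyperbolic case}
Suppose $\sum1/k_i<1$. Then, as is well known, $\sum1/k_i\le41/42$. Also
$$\ell(\Pi_i)\le\frac d{k_i}+\beta\sum_{k<k_i}\Big(\frac1k-\frac1{k_i}\Big)
\le\frac d{k_i}+1.6\,\beta.$$
Hence $2g-2\ge d/42-4.8\,\beta>\beta$, and Lemma~\ref{easy:lem}(a) applies with
any prime from Lemma~\ref{primes:lem}(a).

\paragraph{The cyclic and dihedral cases}
Take any prime from Lemma~\ref{primes:lem}(a). If $k_1=1$, the power map gives
the patch $(1^b),(\so b),(\so b)$, of cost $1$. If $k_1=k_2=2$, we use the
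dihedral cover or the Chebyshev polynomial,
$$(2^j),(2^j),(\so j,\so j)\quad\hbox{if }b=2j,\qquad\quad
(2^j,\so1),(2^j,\so1),(\so b)\quad\hbox{if }b=2j+1.$$
These have costs $1$ and $2$, and the first one occurs whenever $d$ is odd.

\paragraph{The spherical and Euclidean cases}
In the remaining cases let $X$ be the orbifold $S(k_1,k_2,k_3)$, that is, the
sphere with cone points of orders $k_i$ at the $v_i$. We define $L$ as follows:
$$\begin{array}{c|ccc|ccc}
X&S(2,3,3)&S(2,3,4)&S(2,3,5)&S(3,3,3)&S(2,4,4)&S(2,3,6)\\ \hline
L&12&24&60&3&4&6
\end{array}$$
The first three orbifolds are spherical, and their universal cover has degree
$L$. A union of $j$ copies of it, each with one extra socket, is a patch of
degree $jL$ and cost $0$. The last three are Euclidean, and they are covered by a
torus in every degree $jL$ (see~\cite[Section 3]{PP}). With one extra socket this
is a patch of cost $1$. We call all these patches \emph{regular}.

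Let $b_0\ge0$ be minimal such that $d-b_0$ is coprime to $L$. Then $b_0\le1$ if
$L\in\{3,4\}$, while $b_0\le3$ if $L\in\{6,12,24\}$, and $b_0\le5$ if $L=60$. So
for $b_0>0$ we can use the following patch of degree $b_0$, genus $0$ and cost $2$:
$$\begin{array}{lll}
(\so1),(\so1),(\so1);\quad&(2),(\so2),(\so1,\so1);\quad&(2,\so1),(3),(\so2,\so1);\\[2pt]
(2,2),(3,\so1),(\so3,\so1);\quad&(2,2,\so1),(3,\so1,\so1),(5).
\end{array}$$
The first three obviously exist, and the last two are realized
in~\cite[Section 2]{PP}. Choose $p\equiv d-b_0\pmod L$ by
Lemma~\ref{primes:lem}(a). Then $b=b_0+jL$ with $j\ge1$, and we take the union of
the small patch and a regular one. Its cost is at most $2$ if $X$ is spherical,
and at most $3$ if $X$ is Euclidean. This settles $g\ge3$, and also $g=2$ for
spherical $X$.

Suppose that $d$ is coprime to $6$. Then $b_0=0$ and the cost is at most $1$,
unless $L=60$ and $5\mid d$. In that case $d-12$ is coprime to $60$, and we take
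$p\equiv d-12\pmod{60}$. We replace the small patch by
$(2^6),(3^4),(5,5,\so1,\so1)$, the cover $S(5,5)\to S(2,3,5)$
of~\cite[Section 2]{PP}, which has cost $1$.

There remains the case where $g=2$ and $X$ is Euclidean. Then $X$ is the quotient
of $\C$ by the translations in $\Z[e^{2\pi i/L}]$ and the rotation $z\mapsto e^{2\pi i/L}z$.
As in~\cite[Section 3]{PP}, multiplication by a non-zero
$\lambda\in\Z[e^{2\pi i/L}]$ induces an orbifold cover $X\to X$ of degree
$|\lambda|^2$. Taking the three cone points of the source as sockets, we get a
patch of cost $2$, because every other point over $v_i$ has local degree $k_i$.
By Lemma~\ref{primes:lem}(b), for large $d$ we can choose $p$ and $\lambda$ with
$d-p=|\lambda|^2\le\beta$. This completes the proof of
Proposition~\ref{large:prop}.
\finedimo

\section{Small degree}\label{small:sec}
Below $10^{10}$ we use patches of prime or nearly prime degree to show:

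\begin{prop}\label{small:prop}
A candidate $\cC=(\Pi_1,\Pi_2,\Pi_3)$ with $g\ge3$ and $d<10^{10}$ is realizable.
\end{prop}

Since $d\ge2g+1$, by Theorem~\ref{prime:thm} we can assume that $d$ is composite
and $d\ge8$.

\begin{lem}\label{goldbach:lem}
There is an odd prime $p$ such that $b=d-p$ satisfies $1\le b<p$ and one of the
following conditions:
\begin{itemize}
\item[\rm(i)] $b\le3$;
\item[\rm(ii)] $b<d/4$, and $b$ is a prime or $b=4$;
\item[\rm(iii)] $b<d/4$, $d\ge3b+48$, and $b=q+1$ for a prime $q\ge5$.
\end{itemize}
\end{lem}

\begin{proof}
For $d\le113$ take the largest prime below $d$. Then $b\le3$ if $d<27$, and
$b\le5$ in all other cases except $(d,b)=(95,6)$ and $(96,7)$.

For even $m$, let $q(m)$ be the least prime $q$ such that $m-q$ is prime. The
record values computed in~\cite{OHP} show that $q(m)$ is at most $19$, $31$, $73$,
$233$, $9781$ for $4\le m<220$, $556$, $2642$, $63274$, $4\cdot10^{18}$,
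respectively. Hence $q(m)\le m/6$ for $114\le m\le10^{10}$. For $d\ge114$, let $m$
be the even one of $d$ and $d-1$, and take $p=m-q(m)$. Then $b$ is $q(m)$ or
$q(m)+1$, and $b\le d/6+1$ gives the required inequalities.
\end{proof}

\dimo{Proposition~\ref{small:prop}}
Fix $b$ as in Lemma~\ref{goldbach:lem}. By Theorem~\ref{patch:thm} it is enough to
find a patch of degree $b$ and cost at most $g$. By Lemma~\ref{easy:lem}(a) we can
assume that $t:=b+3-2g\ge1$, which excludes (i). We proceed in three steps.

\medskip\noindent\textsc{Step I.} \emph{The general construction.}
Let $t_i\ge0$ be maximal such that the $t_i$ smallest entries of $\Pi_i$ have sum
less than $b$. The $t_i+1$ smallest entries have sum at least $b$ and mean at most
$d/\ell(\Pi_i)$, so $t_i+1\ge b\,\ell(\Pi_i)/d$. Using $b<d/4$ and $g\ge3$ we get
$$t_1+t_2+t_3\ge b-3-\frac{(2g-2)b}d>b-3-\frac{g-1}2\ge t-1.$$
So we can select $t$ of these entries. Complete the selection from each $\Pi_i$
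to a partition of $b$ by adding a single entry, regarded as a socket. We obtain a
candidate $\cE$ of degree $b$ with $t+3$ entries, hence of genus $g-2$. Any
realization of $\cE$ is a patch of cost $g$.

Now $\cE$ is realizable by Theorem~\ref{prime:thm} if $b$ is prime. If $b=4$, then
$t=1$ and Theorem~\ref{cycle:thm} applies. In case (iii), Lemma~\ref{easy:lem}(b)
applies if $g\ge4$. It also applies if some $\Pi_i$ contains a $1$, which we then
include in the selection. So we can assume that (iii) holds, that $g=3$ and
$t=b-3$, and that no entry of $\cC$ equals $1$.

\medskip\noindent\textsc{Step II.} \emph{Some partition, say $\Pi_1$, contains a
$2$, and its entries not exceeding $3$ have sum at least $b$.}
Since $b$ is even, $t_1\le b/2-1$. Let the $t_1$ smallest entries of $\Pi_1$ have
sum $b-m$, and let $k\in\{2,3\}$ be the next entry, so that $1\le m\le k$. If
$(m,k)=(2,3)$, we exchange one of the $2$'s for this $3$, which makes $m=1$. So we
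can assume that $m=1$ or $m=k$.

If $m=1$, we include all these $t_1\le b-3$ entries in the selection of Step I.
Then $\cE$ has genus $1$ and contains a $1$, so it is realizable by
Lemma~\ref{easy:lem}(b).

If $m=k$, then $t_1+1$ entries of $\Pi_1$ form a partition of $b$. For $b\ge8$ we
have $t_1\le b-5$. We select $b-5-t_1$ entries from $\Pi_2$ and $\Pi_3$, and
complete each of these two selections by one socket. The resulting candidate has
$b-2$ entries, hence genus $2$, and it is realizable by Lemma~\ref{easy:lem}(b).
This gives a patch of cost $3$. For $b=6$ the partition is $(2,2,2)$, and we use
$(2,2,2),(\so6),(\so5,\so1)$, which exists by Theorem~\ref{cycle:thm} and has
cost $3$.

\medskip\noindent\textsc{Step III.} \emph{The remaining case.}
Now each $\Pi_i$ either contains no $2$, so that $\ell(\Pi_i)\le d/3$, or its
entries not exceeding $3$ have sum less than $b$, so that
$\ell(\Pi_i)<(d+b)/4<d/3$. If the latter happened for some $i$, we would have
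$d-4<2d/3+(d+b)/4$, that is, $d<3b+48$, contrary to (iii). Hence in each $\Pi_i$
the entries equal to $3$ have sum at least $b$.

Take a straight strip of $b$ triangles in the tessellation of the plane by
equilateral triangles. Its double is a sphere covering $S(3,3,3)$, the double of
one triangle, with degree $b$. The local degree at a vertex is the number of
triangles of the strip incident to it. This number is $3$ except at the four
corners, which we take as sockets. The resulting patch has cost $3$.
\finedimo

\section{Any number of branching points}\label{many:sec}
We now deduce the theorems stated in the Introduction.

\paragraph{Merging two partitions}
Suppose that permutations of types $A$ and $B$ have a product of type $C$. To
\emph{merge} $A$ and $B$ in a candidate is to replace them by $C$. If the result is
a realizable candidate, so is the original one. We use the following results.
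The first three are Lemma 4.2, Corollary 4.4 with Lemma 4.5, and Proposition 5.3
of~\cite{EKS}. The fourth is part of the main theorem of~\cite{BP}.
\begin{itemize}
\item[(1)] If $\nu(A)+\nu(B)\le d-1$, one can achieve $\nu(C)=\nu(A)+\nu(B)$.
\item[(2)] If $\nu(A)+\nu(B)\ge d$, and $A$ and $B$ are not both $(2^{d/2})$, one can
achieve $C=(d)$ or $C=(d-1,1)$.
\item[(3)] For $d\ne4$, the only possible exceptional candidate containing
$(d-1,1)$ is $((2^{d/2}),(2^{d/2}),(d-1,1))$.
\item[(4)] For $d\ne4$ and $g\ge1$, an exceptional candidate containing a partition
of length $2$ is $\cQ_4$, or one of four sporadic candidates of genus $1$, or
$((k,k),(2^k),(2^{k-4},3,5))$, also of genus $1$.
\end{itemize}
In (1) the entries of $C$ are sums of entries of $A$. Indeed, the second
permutation is a product of $\nu(B)$ transpositions, each of which must join two
cycles.

\paragraph{Realizability}
Take $d_0\ge10^{10}$ large enough for Proposition~\ref{large:prop}, and larger than
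the degrees of the sporadic candidates in (4). Let $\cC$ be a candidate that one
of Theorems~\ref{three:thm} to~\ref{one:thm} claims to be realizable. We argue by
induction on the number $n$ of its partitions. Since $g\ge1$ we have $n\ge3$, and
the case $n=3$ is covered by Propositions~\ref{large:prop} and~\ref{small:prop}.
Let $n\ge4$. By Theorem~\ref{cycle:thm} we can assume $d>2$.

Suppose first that two partitions satisfy $\nu(A)+\nu(B)\le d-1$. Merging them by
(1) preserves the degree and the genus. So the induction applies, unless $g=2$,
$d=2k\ge d_0$ and the result is $\cQ_k$. In that case $n=5$, the candidate $\cC$
contains $(2^k)$, and some partition $B'$ of $\cC$ has
$\nu(B')\le(2d+2)/5\le k-1$. We merge $(2^k)$ and $B'$ instead. The new partition
has even entries and differs from $(2^k)$. So the result is not $\cQ_k$, and the
induction applies.

Now suppose that $\nu(A)+\nu(B)\ge d$ for every pair. If at most two partitions
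equal $(2^{d/2})$, we choose a pair containing exactly one of them, or any pair if
there are none, and we merge it by (2). The sum of the $\nu$'s stays even and is at
least $(d-2)+d$, so we obtain a candidate. It contains $(2^{d/2})$ at most once,
so it is realizable by Theorem~\ref{cycle:thm} or by (3).

If three or more partitions equal $(2^k)$, where $d=2k$, then $d$ is even and
hence $g\ge2$. Two fixed-point-free involutions generating a regular dihedral
group have a product of type $(k,k)$. This merge gives a candidate of genus $g-1$
containing $(k,k)$. By (4) it is realizable if $g\ge3$. If $g=2$, it is realizable
unless it equals $((k,k),(2^k),(2^{k-4},3,5))$, which means that $\cC=\cQ_k$.

\paragraph{Exceptionality}
The exceptions that appear in our statements are known
(see~\cite{MS,IKRSS,BP}), and we recall the arguments. Consider a quadratic
differential on $S$ with simple poles at four branching points. Its pull-back has
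order $m-2$ at a point of local degree $m$ over one of them. A realization of
$\cQ_k$ would thus give a quadratic differential in genus $2$ whose zeros have
orders $1$ and $3$, and none exists~\cite{MS}.

For $d=2k$ and for $d=3k$, respectively, the candidates
$$\big((2^k),(2^k),(2^k),(2^{k-2},3,1)\big),\qquad
\big((3^k),(3^k),(3^{k-2},4,2)\big)$$
have genus $1$. If one of them were realizable, we could pull back the above
quadratic differential, or the cubic differential $dx^3/(x^2(x-1)^2)$. This would
give an elliptic function with a single simple zero and a single simple pole,
which is impossible. So there is an exception of genus $1$ in every large degree
not coprime to $6$. Theorems~\ref{three:thm}, \ref{two:thm} and~\ref{one:thm} are
proved.
\finedimo

\end{document}
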